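\documentclass[a4paper,11pt]{article}
\usepackage[a4paper,total={6in,8.6in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Gad}{G^{\mathrm{ad}}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\title{Adjoints and transitive lattices on buildings\\ in a skew polynomial framework}
\author{Claude}
\date{Autonomous unpublished manuscript}

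\begin{document}
\maketitle

\begin{abstract}
Skew polynomial rings over finite fields lie behind the groups of Cartwright and Steger, which act simply transitively on the vertices of buildings of type $\tilde A$ of any rank. In this work, we use the adjoint of skew polynomials to construct discrete groups that are transitive on one type of vertices of buildings of types $\tilde B$ and $\tilde C$, for every rank and every residue field. For unramified quasi-split unitary groups, we obtain a simply transitive action on the hyperspecial vertices. We then determine all absolutely almost simple groups over local fields of positive characteristic, of absolute rank at least $22$ and relative rank at least $2$, whose adjoint group has a discrete subgroup transitive on the facets of some type. They are $\SL_n$ and the special unitary groups over quadratic extensions of discriminant exponent at most $2$. In this range, every such subgroup comes from a skew polynomial ring.
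\end{abstract}

\section{Introduction}

The skew polynomial rings of Ore \cite{Ore} are among the simplest noncommutative rings with a Euclidean algorithm. We are concerned with $R=\F_{q^n}[x;\sigma]$, where $\sigma$ generates $\Gal(\F_{q^n}/\F_q)$ and $xa=\sigma(a)x$ for $a\in\F_{q^n}$. Each monic irreducible $P(y)\neq y$ in $\F_q[y]$, of degree $s$, gives a matrix algebra
\begin{equation}\label{eq:quotient}
R_P=R/RP(x^n)\cong M_n(\F_{q^s}),
\end{equation}
see \cite{Jac}. These quotients are a rich source of rank-metric codes \cite{She}. G\'omez-Torrecillas, Lobillo, Navarro and Santonastaso \cite{GLNS} showed that the \emph{adjoint}
\begin{equation}\label{eq:theta}
\Theta:\sum_i a_ix^i\longmapsto\sum_i\sigma^{-i}(a_i)x^{-i}
\end{equation}
is an anti-isomorphism from $R_P$ to $R_{\hat P}$, with $\hat P$ the reciprocal of $P$, and that it corresponds to matrix transposition. Santonastaso and Zhou \cite{SZ} have since obtained maximum additive Hermitian codes from skew polynomial rings.

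The same ring appears in the theory of Bruhat--Tits buildings. A simple algebraic group over a local field is transitive on the facets of each type of its building, but its discrete subgroups very rarely are. The problem is to decide \emph{which buildings admit a discrete group that is transitive on the facets of some type}. Such groups are useful because they describe the building by finitely many generators and relations. For instance, they underlie the explicit Ramanujan complexes of \cite{LSV}.

Kantor, Liebler and Tits \cite{KLT} settled the case of chambers. In characteristic zero, the finiteness theorems of Borel and Prasad \cite{BP} confine the general problem to bounded rank. Mohammadi and Salehi Golsefidy \cite{MSG} then described the vertex-transitive groups in dimension at least four, and proved that there are none in dimension greater than seven. Positive characteristic behaves differently. Extending work in rank two \cite{CMSZ}, Cartwright and Steger \cite{CS} used the division ring of fractions of $R$ to construct, for all $n$ and $q$, a group acting simply transitively on the vertices of the building of $\PGL_n(\F_q((t)))$.

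To our knowledge, no examples of unbounded rank were known on any other buildings, and the problem has remained open in positive characteristic, even for large rank.

In this paper, we solve it for absolute rank at least $22$ and relative rank at least $2$. We first lift the correspondence between adjoint and transposition from the quotients \eqref{eq:quotient} to the completions of $R$, where $\Theta$ becomes the adjoint of a Hermitian form. We then show that two unitary groups defined by $\Theta$ have class number one. This gives groups that act simply transitively on the hyperspecial vertices of buildings of type $\tilde C_m$, for all $m$ and $q$ (Theorem \ref{th:simply}). It also gives groups transitive on one type of vertices for every unitary group over a quadratic extension of discriminant exponent at most $2$, hence for every unitary group in odd characteristic (Theorem \ref{th:unitary}).

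We complete the solution by proving that these buildings and those of $\SL_n$ are the only ones in large rank, and that every transitive lattice on them comes from a skew polynomial ring (Theorems \ref{th:structure} and \ref{th:main}). Here we follow the strategy of \cite{BP,MSG}, which compares Prasad's volume formula with an index bound. In addition, for all $n\geq3$ and $q\geq4$ we obtain simply transitive groups in type $\tilde A_{n-1}$ that are not commensurable with those of Cartwright and Steger.

\section{Skew polynomial rings and their completions}

We start with the notation. Let $q$ be a prime power, $n\geq3$, $L=\F_{q^n}$, and let
\[
A=L[x,x^{-1};\sigma],\qquad y=x^n,\qquad Z=\F_q[y,y^{-1}],\qquad E=\F_q(y).
\]
The centre of $A$ is $Z$, and $D=A\otimes_ZE$ is a division algebra of degree $n$ over $E$. Every right ideal of $A$ is principal. The units of $A$ are the monomials $ax^i$ with $a\neq0$, so $A^\times/Z^\times$ is finite. The reductions of $A$ modulo the maximal ideals of $Z$ are the algebras \eqref{eq:quotient}.

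The reduced norm $\Nrd$ is the determinant of the representation that sends $a\in L$ to $\mathrm{diag}(a,\sigma(a),\ldots,\sigma^{n-1}(a))$, and $x$ to a cyclic permutation matrix with one entry $1$ replaced by $y$. For $0\neq f\in A$, the lowest and highest exponents of $y$ in $\Nrd(f)\in Z$ equal the lowest and highest exponents of $x$ in $f$. The lowest exponent extends to a homomorphism $\ord:D^\times\to\ZZ$. We refer to \cite[Chapter 1]{Jac} for this background.

Write $e\mapsto\bar e$ for the $\F_q$-automorphism of $E$ with $\bar y=y^{-1}$, and set
\[
z=y+y^{-1},\qquad O=\F_q[z],\qquad K=\F_q(z).
\]
Then $Z=O[y]$ and $y^2-zy+1=0$. The extension $E/K$ is separable quadratic, with different $(y-y^{-1})$ and discriminant $(z^2-4)$ over $O$. The place $z=\infty$ splits in $E$.

By a \emph{prime} we mean a maximal ideal $v$ of $O$. We fix a generator $\pi$ of $v$. If $v$ splits, say $vZ=(P)(\bar P)$, we take $\pi=P\bar P$. A subscript $v$ denotes the tensor product with the completion $O_v$. Every finitely generated torsion-free $O$-module $S$ is free, so
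\begin{equation}\label{eq:intersection}
S[1/\pi]\cap S_v=S,\qquad\text{and in particular}\qquad A[1/\pi]^\times\cap A_v^\times=A^\times .
\end{equation}

The next lemma is the standard passage from principal ideals to transitivity.

\begin{lemma}\label{lm:approx}
For every prime $v$, the following hold.
\begin{enumerate}[I)]
\item $D_v^\times=A[1/\pi]^\times A_v^\times$.
\item $A[1/\pi]^\times\cap E_v^\times A_v^\times=Z[1/\pi]^\times A^\times$. Hence $A[1/\pi]^\times$ has discrete image in $D_v^\times/E_v^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
I) Let $g\in D_v^\times$. After multiplying by a power of $\pi$, we have $\pi^jA_v\subseteq gA_v\subseteq A_v$ for some $j\geq0$. Write $A\cap gA_v=fA$. Since $\pi^j\in fA$, the element $f$ is a unit of $A[1/\pi]$. Since $A/\pi^jA=A_v/\pi^jA_v$, we have $fA_v=gA_v$, that is, $f^{-1}g\in A_v^\times$.

II) As $Z$ is a principal ideal domain, $E_v^\times=Z[1/\pi]^\times Z_v^\times$. The equality now follows from \eqref{eq:intersection}. Thus the image of $A[1/\pi]^\times$ meets the image of $A_v^\times$, which is open, in a quotient of the finite group $A^\times/Z^\times$.
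\end{proof}

The \emph{discriminant exponent} of an extension $F'/F$ of local fields is the valuation of its discriminant in $F$.

\begin{lemma}\label{lm:extensions}
Let $F$ be a local field of positive characteristic with residue field $\F_q$, and let $F'/F$ be separable quadratic of discriminant exponent at most $2$. If $F'/F$ is unramified, it is isomorphic to $E_v/K_v$ for every inert prime $v$ of degree one, and such primes exist. Otherwise, it is isomorphic to $E_v/K_v$ for every ramified prime $v$.
\end{lemma}

\begin{proof}
Choose $\zeta\neq\pm1$ with $\zeta^{q+1}=1$. Then $\zeta\notin\F_q$, so the prime $(z-\zeta-\zeta^{-1})$ is inert. The first claim follows from the uniqueness of unramified extensions.

Let $F'/F$ be ramified. The ramified primes $(z\pm2)$ have degree one. If $q$ is odd, both extensions are obtained by adjoining the square root of a uniformiser. If $q$ is even, write $F'=F(u)$ with $u^2+u$ of odd negative valuation $-j$. The discriminant exponent is $j+1$, so $u^2+u=1/t$ for a uniformiser $t$. On the other hand, $u'=(y+1)/z$ generates $E/K$ and satisfies $u'^2+u'=1/z$. In both cases, we identify $F$ with $K_v$ by matching the uniformisers.
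\end{proof}

\section{Adjoint theory for the completions}

We write $f^*=\Theta(f)$ for the map \eqref{eq:theta} on $A$. It is the anti-automorphism of order two that fixes $L$ and inverts $x$. It acts on $Z$ as $e\mapsto\bar e$, so it is $O$-linear and extends to $D$ and $D_v$. The following result lifts the description of transposition in \cite{GLNS} to $A_v$.

\begin{theorem}\label{th:model}
For every prime $v$, there exist a $Z_v$-algebra isomorphism $\M_v:A_v\to M_n(Z_v)$ and a symmetric matrix $J_v\in\GL_n(O_v)$ such that
\[
\overline{\M_v(f)}^{\top}J_v=J_v\M_v(f^*)\qquad\text{for all }f\in A_v .
\]
\end{theorem}

\begin{proof}
The ring $W=L\otimes_{\F_q}Z_v$ is an \'etale cyclic extension of $Z_v$. Here $\sigma$ acts on the first factor, and the bar acts on the second. The norm $\N:W^\times\to Z_v^\times$ is surjective, so there is a unit $\omega$ with $\N(\omega)=y$. The unit $\omega\bar\omega$ of $L\otimes O_v$ has norm $y\bar y=1$. By Hilbert's Theorem 90 for \'etale cyclic extensions of a local ring, there is a unit $\lambda$ of $L\otimes O_v$ with $\sigma(\lambda)=\lambda\omega\bar\omega$.

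Let $L$ act on $W$ by multiplication, and let $x$ act by $\xi\mapsto\omega\sigma(\xi)$. Then $x^n$ acts as $y$. An $\F_q$-basis of $L$ therefore gives a $Z_v$-algebra homomorphism $\M_v:A_v\to M_n(Z_v)$. Modulo a maximal ideal of $Z_v$, its domain is simple of dimension $n^2$, so the reduction is bijective. By Nakayama's Lemma, $\M_v$ is an isomorphism.

The form $\langle\xi,\eta\rangle=\Tr_{W/Z_v}(\lambda\bar\xi\eta)$ has a symmetric Gram matrix $J_v\in\GL_n(O_v)$. The elements of $L$ are self-adjoint for it, and
\[
\langle x\xi,x\eta\rangle=\Tr\big(\lambda\omega\bar\omega\,\sigma(\bar\xi\eta)\big)=\Tr\big(\sigma(\lambda\bar\xi\eta)\big)=\langle\xi,\eta\rangle .
\]
Hence $\langle f\xi,\eta\rangle=\langle\xi,f^*\eta\rangle$ for all $f\in A_v$, as required.
\end{proof}

In particular, $\Nrd(f^*)=\overline{\Nrd(f)}$. Moreover, if $h^*=\pm h\neq0$ in $A$, the equation $g^*hg=h$ says that $\M_v(g)$ preserves the Hermitian or skew-Hermitian form $J_v\M_v(h)$.

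We will use $h=1$ and, when $n$ is even, a second choice. For even $n$ and $a\in L^\times$, set
\[
h_a=ax-x^{-1}a,\qquad \zeta(a)=\N_{L/\F_{q^2}}(a)^{q-1}.
\]
Then $h_a^*=-h_a$, and $\zeta$ is a homomorphism onto the group of $(q+1)$-th roots of unity.

\begin{lemma}\label{lm:ha}
Let $n$ be even and $a,a'\in L^\times$.
\begin{enumerate}[I)]
\item $\Nrd(h_a)=-\N_{L/\F_q}(a)\,\big(z-\zeta(a)-\zeta(a)^{-1}\big)$.
\item If $\Nrd(h_{a'})\in\F_q^\times\Nrd(h_a)$, then $w^*h_{a'}w=h_a$ for some $w\in A^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
I) We have $h_a=x^{-1}(\sigma(a)x^2-a)$ and $\Nrd(x)=-y$. The matrix of $x^2$ permutes the even and the odd coordinates in two cycles of length $n/2$, each of weight $y$. With $\alpha=\N_{L/\F_{q^2}}(a)$, it follows that
\[
\Nrd(\sigma(a)x^2-a)=(\alpha-\alpha^qy)(\alpha^q-\alpha y)=\alpha^{q+1}y\,\big(z-\zeta(a)-\zeta(a)^{-1}\big).
\]

II) By I), $\zeta(a')=\zeta(a)^{\pm1}$. For $b\in L^\times$ we have
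\[
x^*h_{a'}x=h_{\sigma^{-1}(a')},\qquad b^*h_{a'}b=h_{a'b\sigma(b)} .
\]
The first operation inverts $\zeta(a')$, so we may assume that $\zeta(a')=\zeta(a)$. The kernel of $b\mapsto b\sigma(b)$ consists of the $q+1$ elements of norm one in $\F_{q^2}$, so its image has index $q+1$ in $L^\times$. This image lies in $\ker\zeta$, and hence equals it. Thus $a=a'b\sigma(b)$ for some $b$.
\end{proof}

Suppose that $v$ does not split. Nondegenerate Hermitian forms over $E_v/K_v$ are classified by their dimension and their determinant modulo norms. For odd $n$ there is a single form up to scaling. For even $n$ there are two forms, and $J$ is the hyperbolic one exactly when $(-1)^{n/2}\det J$ is a norm. Multiplication by $y-y^{-1}$ turns a skew-Hermitian form $H$ into a Hermitian one, and shows that $H$ is hyperbolic exactly when $\det H$ is a norm.

\begin{proposition}\label{prop:local}
Let $n$ be even and $\zeta(a)\neq\pm1$. Put $H_v=J_v\M_v(h_a)$.
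\begin{enumerate}[I)]
\item At the inert prime $v_a=(z-\zeta(a)-\zeta(a)^{-1})$, the form $J_v$ is hyperbolic and $H_v$ is not.
\item At every ramified prime, $H_v$ is hyperbolic. Moreover, every isometry of $H_v$ in $\GL_n(Z_v)$ has determinant $u/\bar u$ for some $u\in Z_v^\times$.
\item At some ramified prime, $J_v$ is not hyperbolic.
\end{enumerate}
\end{proposition}

\begin{proof}
I) At an inert prime, the norms are the elements of even valuation. Now $\det J_v$ is a unit, and $\det H_v$ has valuation one by Lemma \ref{lm:ha}.

II) Here $H_v\in\GL_n(Z_v)$, and $H_v=T-\bar T^\top$ with $T=J_v\M_v(ax)$. The bar is the identity modulo the different $\mathfrak D$, so $H_v$ is nondegenerate and alternating modulo $\mathfrak D$. Splitting off one plane at a time, we write $Z_v^n$ as an orthogonal sum of planes with Gram matrices
\[
\begin{pmatrix}b&1\\-1&c\end{pmatrix},\qquad b,c\in\mathfrak D .
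\]
Each determinant $1+bc$ lies in $K_v$ and is congruent to $1$ modulo the discriminant. For a quadratic extension the discriminant is the conductor, so $1+bc$ is a norm \cite[Chapter XV]{Serre}. Hence $H_v$ is hyperbolic.

Let $g\in\GL_n(Z_v)$ be an isometry. Modulo $\mathfrak D$ it is symplectic, and taking Pfaffians gives $\det g\equiv1\pmod{\mathfrak D}$. By Hilbert's Theorem 90, $\det g=u/\bar u$, where $u$ is a unit or a uniformiser of $Z_v$. If $u$ were a uniformiser, then $u-\bar u$ would generate $\mathfrak D$, and $u/\bar u-1$ would not lie in $\mathfrak D$. So $u$ is a unit.

III) Consider $\eta=(-1)^{n/2}\Nrd(h_a)\in K$. It is not a norm at $v_a$. It is a norm at every other unramified prime, where it is a unit, and at the split place $z=\infty$. By the reciprocity law, $\eta$ is not a norm at some ramified prime $v$. There $\det H_v=\eta\cdot(-1)^{n/2}\det J_v$ is a norm by II), so $(-1)^{n/2}\det J_v$ is not.
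\end{proof}

\section{Unitary theory}

We now show that the factorisation in Lemma \ref{lm:approx} can be carried out inside the unitary groups of $1$ and $h_a$. The reason is that the reduced norm of a skew polynomial determines its lowest and highest exponents. This leaves very few Hermitian elements with a prescribed norm.

\begin{theorem}\label{th:one}
Let $v$ be a prime, and let $g\in D_v$ satisfy $g^*g=\pi^j$, with $jn$ even. Then $g\in\gamma A_v^\times$ for some $\gamma\in A[1/\pi]^\times$ with $\gamma^*\gamma=\pi^j$ and $\ord(\gamma)=0$.
\end{theorem}

\begin{proof}
By Lemma \ref{lm:approx}, there is $u\in A_v^\times$ with $f=gu\in A[1/\pi]^\times$. By \eqref{eq:intersection}, the element
\[
b=\pi^{-j}f^*f=u^*u
\]
is a unit of $A$, hence a monomial. Since $b^*=b$, it lies in $L^\times$.

We claim that $b$ is a square in $L$. This is clear for even $q$. For odd $q$, at least one of the points $y=1$ and $y=-1$ does not lie above $v$. Evaluating
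\[
\N_{L/\F_q}(b)=\pi^{-jn}\,\Nrd(f)\,\overline{\Nrd(f)}
\]
at such a point shows that $\N_{L/\F_q}(b)$ is a square in $\F_q$. This proves the claim.

Write $b=c^2$. Since $c^*=c$ and $x^*x=1$, we can take $\gamma=fc^{-1}x^{-\ord(f)}$.
\end{proof}

\begin{theorem}\label{th:two}
Let $n$ be even, let $v$ be a prime, and let $g\in D_v$ satisfy $g^*h_ag=h_a$. Then $g\in\gamma A_v^\times$ for some $\gamma\in A[1/\pi]^\times$ with $\gamma^*h_a\gamma=h_a$.
\end{theorem}

\begin{proof}
Take $f=gu$ as above, and put $h'=f^*h_af=u^*h_au$. Consider the $O$-module
\[
S=\{e-e^*:e\in A\}=\Big\{\sum_{i\geq1}(a_ix^i-x^{-i}a_i):a_i\in L,\ \text{almost all zero}\Big\}.
\]
Since $h_a=ax-(ax)^*$, the two expressions for $h'$ show that $h'\in S[1/\pi]\cap S_v=S$. They also show that $\Nrd(h')/\Nrd(h_a)$ is a unit of both $O[1/\pi]$ and $O_v$, hence a constant. So the highest exponent of $x$ in $h'$ is $1$, and $h'=h_{a'}$ for some $a'\in L^\times$. With $w$ as in Lemma \ref{lm:ha}, the element $\gamma=fw$ has the required properties.
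\end{proof}

\section{Application on Bruhat--Tits buildings}

We now turn the preceding factorisations into transitive actions, and then prove that no other buildings occur in large rank.

We first recall the notions we need, following \cite{Tits}. Let $F$ be a local field of positive characteristic. Let $G$ be an absolutely almost simple, simply connected $F$-group, with adjoint group $\Gad$ and building $X$. The group $\Gad(F)$ acts properly on the locally finite complex $X$, and each of its compact subgroups fixes a point. The group $G(F)$ preserves types and is transitive on the facets of each type. The stabilisers of facets in $G(F)$ are the \emph{parahoric subgroups}.

If $G$ is quasi-split and splits over an unramified extension, then $X$ has \emph{hyperspecial} vertices, and $\Gad(F)$ permutes them transitively. For $\SL_n$, all vertices are hyperspecial. For a unitary group, they correspond to the homothety classes of lattices that are self-dual up to a scalar. In even dimension, these are all the special vertices.

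\begin{definition}
A \textbf{transitive lattice} is a discrete subgroup $\Gamma$ of $\Gad(F)$ such that all facets of $X$ of some type lie in a single $\Gamma$-orbit.
\end{definition}

Such a group has finitely many orbits on chambers, so it is cocompact and finitely generated. We record the known examples in type $\tilde A$.

\begin{theorem}[see \cite{CS} and \cite{LSV}]\label{th:CS}
For all $n\geq3$ and all $q$, the group $\PGL_n(\F_q((t)))$ has a discrete subgroup acting simply transitively on the vertices of its building. It is an arithmetic group attached to the inner form $\SL_1(D)$.
\end{theorem}

The equations $g^*g=1$ and $\Nrd(g)=1$ define a $K$-group $\SU(D,*)$, which is an outer form of $\SL_n$. The $K_v$-points of its adjoint group are the \emph{similitudes}, that is, the $g\in D_v^\times$ with $g^*g\in K_v^\times$, taken modulo $E_v^\times$. For an unramified prime $v$, let $\Gamma_v$ be the image in this adjoint group of
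\[
\big\{\gamma\in A[1/\pi]^\times:\ \gamma^*\gamma\in\pi^{\ZZ},\ \ord(\gamma)=0\big\}.
\]

\begin{theorem}\label{th:simply}
The group $\Gamma_v$ is discrete and acts simply transitively on the hyperspecial vertices. In particular, for every $n\geq3$ the following hold.
\begin{enumerate}[I)]
\item For every $q$, there is a lattice acting simply transitively on the hyperspecial vertices of the building of the unramified quasi-split group $\SU_n$ over $\F_q((t))$.
\item For every $q\geq4$, some $\Gamma_v$ acts simply transitively on all vertices of the building of $\PGL_n(\F_q((t)))$.
\end{enumerate}
\end{theorem}

\begin{proof}
We identify the local group by Theorem \ref{th:model}. If $v$ is inert, it is the special unitary group of the unimodular form $J_v$, which is quasi-split. If $v$ splits, then $Z_v=O_v\times O_v$, and $g=(g_1,g_2)$ satisfies $g^*g=\mu$ exactly when $g_2^\top J_vg_1=\mu J_v$. So $g\mapsto g_1$ identifies the adjoint group with $\PGL_n(K_v)$. In both cases, the similitudes in $E_v^\times A_v^\times$ form the stabiliser of a hyperspecial vertex $o$. Discreteness follows from Lemma \ref{lm:approx}.

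Every hyperspecial vertex has the form $go$ for a similitude $g$. After scaling $g$ by $E_v^\times$, we have $g^*g=1$ if $v$ splits, and $g^*g=\pi^j$ if $v$ is inert. In the latter case $\pi^{jn}$ is a norm from $E_v$, so $jn$ is even. By Theorem \ref{th:one}, $go\in\Gamma_vo$.

Suppose that $\gamma$ represents an element of $\Gamma_v$ fixing $o$. By Lemma \ref{lm:approx}, $\gamma=ex^ib$ with $b\in L^\times$. Here $e$ is a power of $\pi$ if $v$ is inert, and a product of powers of $P$ and $\bar P$ if $v$ splits. In both cases $e\bar e\in\pi^{\ZZ}$, so $\gamma^*\gamma=e\bar e\,b^2$ forces $b=\pm1$. Also $\ord(\gamma)=0$ and $\ord(e)\in n\ZZ$, so $n$ divides $i$. Thus $\gamma$ is central, and the action is simply transitive.

For I), take an inert prime of degree one. For II), take $v=(z-c-c^{-1})$ with $c\in\F_q\setminus\{0,1,-1\}$.
\end{proof}

The ramified primes and the elements $h_a$ give the remaining unitary groups.

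\begin{theorem}\label{th:unitary}
Let $F'/F$ be separable quadratic of discriminant exponent at most $2$. Let $G$ be the special unitary group of a nondegenerate Hermitian form of dimension $n\geq3$ over $F'$. Then $\Gad(F)$ has a discrete type-preserving subgroup that is transitive on the vertices of some type.
\end{theorem}

\begin{proof}
By Lemma \ref{lm:extensions} and Proposition \ref{prop:local}, we may assume that $F'/F=E_v/K_v$ and that $G$ is the special unitary group of $J_v\M_v(h)$, where $v$ and $h$ are as in Table \ref{tab:cases}. Put
\[
U=\{g\in D_v^\times:g^*hg=h\},\qquad C=U\cap A_v^\times .
\]

We claim that the compact group $C$ preserves types. Fix a Witt decomposition with $r$ hyperbolic planes and anisotropic part $V_0$, and let $U(V_0)$ be the unitary group of $V_0$. The subgroup $(Z_v^\times)^r\times U(V_0)$ of $U$ centralises a maximal split torus, so it acts by translations on the corresponding apartment. Being compact, it fixes this apartment pointwise, and so it preserves types. Since $G(F)$ preserves types, so does every element of $U$ whose determinant is attained on this subgroup.

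These determinants include all $u/\bar u$ with $u\in Z_v^\times$. They include every element of norm one if $v$ is inert or $V_0\neq0$. In the remaining case, $v$ is ramified, the form is hyperbolic and $h=h_a$. The claim then follows from part II) of Proposition \ref{prop:local}.

The group $C$ fixes a point and preserves types, so it fixes a vertex $o$. Every vertex of the same type equals $go$ for some $g\in G(F)$. By Theorem \ref{th:one} or Theorem \ref{th:two}, $g=\gamma c$ with $\gamma\in U\cap A[1/\pi]^\times$ and $c\in C$. Then $\gamma$ preserves types and $\gamma o=go$. So the type-preserving subgroup of $U\cap A[1/\pi]^\times$ is transitive on these vertices. Its image in $\Gad(F)$ is discrete by Lemma \ref{lm:approx}.
\end{proof}

\begin{table}[ht]
\centering\small
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$F'/F$ & $n$ & \textbf{Form} & \textbf{Coxeter type} & $h$ & $v$\\ \hline
unramified & $2m+1$ & any & $\tilde C_m$ & $1$ & inert of degree one\\
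unramified & $2m$ & hyperbolic & $\tilde C_m$ & $1$ & $v_a$\\
unramified & $2m$ & not hyperbolic & $\tilde C_{m-1}$ & $h_a$ & $v_a$\\ \hline
ramified & $2m+1$ & any & $\tilde C_m$ & $1$ & ramified\\
ramified & $2m$ & hyperbolic & $\tilde B_m$ & $h_a$ & ramified\\
ramified & $2m$ & not hyperbolic & $\tilde C_{m-1}$ & $1$ & as in Proposition \ref{prop:local} III)\\ \hline
\end{tabular}
\caption{The unitary buildings of Theorem \ref{th:unitary}, with $\zeta(a)\neq\pm1$.}
\label{tab:cases}
\end{table}

We now pass to the converse. It rests on two known results.

\begin{theorem}[see \cite{Mar,Ven} and \cite{Har1,Har2}]\label{th:arith}
Let $G$ have $F$-rank at least $2$, and let $\Gamma$ be a cocompact lattice in $\Gad(F)$. There are a global function field $k$, a place $v_0$ with $k_{v_0}=F$, and a $k$-structure on $G$, such that $\Gamma$ lies in $\Gad(k)$ and is commensurable with the image of a $\{v_0\}$-arithmetic subgroup of $G(k)$. Up to isomorphism, these data depend only on the commensurability class of $\Gamma$. The $k$-group $G$ is anisotropic, and is therefore of type $A$.
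\end{theorem}

Let $G$ be such a $k$-group, of type $A_{n-1}$. It is defined by a central simple algebra $B$ of degree $n$ over a field $\ell$. In the \emph{inner} case, $\ell=k$ and $G=\SL_1(B)$. In the \emph{outer} case, $\ell/k$ is separable quadratic and $G$ is the special unitary group of an involution of the second kind on $B$.

From now on, $v$ runs over the places of $k$. Let $r$ be the size of the constant field of $k$, and put $r_v=r^{\deg v}$. Let $g_k$ and $g_\ell$ be the genera, and let $\delta$ be the degree of the discriminant of $\ell/k$. By the Riemann--Hurwitz formula, $\delta$ is even and $2g_\ell\leq4g_k+\delta$.

Let $d_v$ be the local index of $B$ at a place above $v$. In the outer case, $d_v=1$ unless $v$ splits in $\ell$, and then the two invariants above $v$ are opposite. Set
\[
\rho=\sum_v\deg(v)\Big(1-\frac1{d_v}\Big).
\]

A family of parahoric subgroups $P_v\subseteq G(k_v)$ is \emph{coherent} if, for almost all $v$, the group $P_v$ consists of the integral points of a fixed model of $G$. We state Prasad's formula with the Tamagawa number equal to $1$, see \cite{GL}.

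\begin{theorem}[see {\cite[Theorem 3.7 and Proposition 2.10]{Pra}}]\label{th:prasad}
Let $(P_v)$ be coherent, and let $\Lambda=G(k)\cap\prod_{v\neq v_0}P_v$. For the Haar measure giving $P_{v_0}$ volume one,
\[
\vol(G(F)/\Lambda)=r^{(g_k-1)(n^2-1)+\delta s/2}\prod_ve_v .
\]
Here $s=(n-1)(n+2)/2$ for odd $n$, and $s=(n-2)(n+1)/2$ for even $n$. All the local factors satisfy $e_v\geq1$. If $v$ is unramified in $\ell$ and $M_v$ is the reductive quotient of $P_v$, then
\[
e_v=\frac{r_v^{(\dim M_v+n^2-1)/2}}{|M_v(\F_{r_v})|},
\]
and $e_v\geq r_v^n/(r_v+1)$ unless $P_v$ is hyperspecial.
\end{theorem}

\begin{proposition}\label{prop:inequality}
Let $G$ have $F$-rank at least $2$, and let $\Gamma$ be a transitive lattice, with data as above. If $n\geq23$, then
\[
2g_k+\frac{\delta}{2}+\rho<\frac{23}{10}.
\]
\end{proposition}

\begin{proof}
For $v\neq v_0$, the group $\Gamma$ is relatively compact in $\Gad(k_v)$, so it stabilises a facet of the building at $v$. Let $P_v$ be the parahoric subgroup of this facet. Since $\Gamma$ is finitely generated, we may choose the family to be coherent. Let $P_{v_0}$ be the parahoric subgroup of a facet of the type on which $\Gamma$ is transitive. Let $\Sigma$ be the finite set of places that are unramified in $\ell$ and at which $P_v$ is not hyperspecial.

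Let $\Gamma_1$ be the intersection of $\Gamma$ with the image of $G(k)$. By the choice of the $P_v$, it lies in the image of $\Lambda$. Hence $\Lambda$ has at most $[\Gamma:\Gamma_1]$ orbits on $G(F)/P_{v_0}$. Each orbit contributes at most $1$ to the covolume, so
\begin{equation}\label{eq:volindex}
\vol(G(F)/\Lambda)\leq[\Gamma:\Gamma_1].
\end{equation}

We first bound the index. The group $\Gad(k)$ lies in $B^\times/\ell^\times$, so the reduced norm gives a homomorphism $\nu:\Gamma\to\ell^\times/\ell^{\times n}$. The elements of its kernel have representatives of reduced norm one. In the inner case, the kernel is therefore $\Gamma_1$. In the outer case, such a representative is a similitude whose multiplier is an $n$-th root of unity. Thus $[\ker\nu:\Gamma_1]\leq n$ in both cases.

Let $S$ be the set of places of $\ell$ above $\Sigma\cup\{v_0\}$, so that $|S|\leq2|\Sigma|+2$. Let $b\in B^\times$ represent an element of $\Gamma$, and let $w\notin S$ be a place above $v$. We claim that $n$ divides the valuation $w(\Nrd b)$. If $v$ is unramified in $\ell$, then $b$ fixes a hyperspecial vertex. So, at $w$, it is a scalar times an automorphism of a lattice, and the claim follows. If $v$ is ramified and $\mu$ is the multiplier of $b$, then $\N_{\ell/k}(\Nrd b)=\mu^n$ gives $w(\Nrd b)=n\,v(\mu)$.

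The classes in $\ell^\times/\ell^{\times n}$ with this property form an extension of the $n$-torsion of the $S$-class group by the $S$-units modulo $n$-th powers. The group of $S$-units is generated by $|S|$ elements. The $S$-class group is a finite quotient of the divisor class group, which is generated by $2g_\ell+1$ elements. Therefore
\begin{equation}\label{eq:index}
[\Gamma:\Gamma_1]\leq n\cdot n^{|S|+2g_\ell+1}\leq n^{2|\Sigma|+4g_k+\delta+4}.
\end{equation}

Next we bound the local factors. Put $\tau=\log_2n$ and $c=n^2/2-n$, and note that $4\tau\leq n-2$. We claim that
\begin{equation}\label{eq:localfactor}
\log_r(e_v/n^2)\geq c\,\deg(v)(1-1/d_v)\qquad\text{for all }v\in\Sigma .
\end{equation}
If $d_v=1$, this holds because $e_v\geq2^{n-2}\geq n^2$. Let $d=d_v>1$. Then $G(k_v)$ is the group $\SL_{n/d}$ over a division algebra of degree $d$, and $M_v(\F_{r_v})$ is the kernel of a surjection
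\[
\prod_i\GL_{m_i}(\F_{r_v^d})\longrightarrow\F_{r_v}^\times,\qquad\text{with }\sum_im_i=n/d .
\]
Hence $\dim M_v=d\sum_im_i^2-1\leq n^2/d-1$ and $|M_v(\F_{r_v})|\leq2r_v^{\dim M_v}$. It follows that
\[
\log_r(e_v/n^2)\geq\frac{n^2}{2}\deg(v)(1-1/d)-1-2\tau .
\]
As $\deg(v)(1-1/d)\geq1/2$ and $1+2\tau\leq n/2$, this gives \eqref{eq:localfactor}.

Every place with $d_v>1$ belongs to $\Sigma$. So Theorem \ref{th:prasad}, together with \eqref{eq:volindex}, \eqref{eq:index} and \eqref{eq:localfactor}, yields
\[
g_k(n^2-1-4\tau)+\delta\Big(\frac s2-\tau\Big)+c\rho\leq n^2-1+4\tau<n^2+n .
\]
The coefficient of $g_k$ is at least $2c$, and that of $\delta$ is at least $c/2$. We conclude that
\[
2g_k+\frac\delta2+\rho<\frac{n^2+n}{c}=\frac{2(n+1)}{n-2}\leq\frac{48}{21}<\frac{23}{10}.\qedhere
\]
\end{proof}

This inequality forces the algebra $B$ to come from a skew polynomial ring.

\begin{theorem}\label{th:structure}
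Under the hypotheses of Proposition \ref{prop:inequality}, the fields $k$ and $\ell$ are rational and $\delta\leq2$. Moreover, $B\cong M_m(\Delta)$, where $\Delta$ is the division ring of fractions of a skew polynomial ring over a finite field. We have $m=1$ in the inner case, and $m\leq2$ in the outer case.
\end{theorem}

\begin{proof}
Write $B=M_m(\Delta)$, with $\Delta$ a division algebra of degree $d$. In the inner case, anisotropy gives $m=1$. In the outer case, $G$ is the group of an anisotropic Hermitian form on $\Delta^m$. Isotropy of a vector is expressed by $d^2$ quadratic forms over $k$ in $2md^2$ variables. Since $k$ is a $C_2$ field, such a system has a nonzero solution when $2md^2>4d^2$ \cite{Lang}. Thus $m\leq2$.

The least common multiple of the $d_v$ is $d\geq n/2>6$. In particular $\rho\geq1/2$, and Proposition \ref{prop:inequality} gives $g_k=0$ and $\delta\in\{0,2\}$. So $k$ and $\ell$ have genus zero, and hence are rational. We show that $B$ ramifies at exactly two places of $\ell$, both rational.

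\emph{The inner case.} List the indices $d_v>1$, each $\deg v$ times, as $d_1\leq\dots\leq d_t$. Then $\rho=\sum_i(1-1/d_i)<23/10$, so $t\leq4$. The local invariants add up to zero. So at least two places ramify, and deleting one term of the list does not change its least common multiple, which is $n$.

If $t=4$, the inequality forces $d_1=d_2=d_3=2$, so $n=2$, which is impossible. Let $t=3$, so that $\mathrm{lcm}(d_1,d_2)=n\geq23$. If $d_2\geq10$, then $\rho\geq\frac12+\frac9{10}+\frac9{10}=\frac{23}{10}$. If $d_2\leq9$, then $d_1\geq3$ and $d_2\geq6$, so $\rho\geq\frac23+\frac56+\frac56=\frac73$. Both contradict the inequality. Hence $t=2$, as required.

\emph{The outer case.} If $\delta=2$, list each $d_v>1$ exactly $\deg v$ times. If $\delta=0$, then $\ell/k$ is the constant field extension and the split places have even degree; list each $d_v>1$ exactly $\deg(v)/2$ times. In both cases,
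\[
\sum_i(1-1/d_i)<\frac{13}{10}.
\]
The only such lists with more than one term are $(2,2)$, $(2,3)$ and $(2,4)$, and their least common multiples are at most $6$. So the list has one term. The corresponding place of $k$ splits into two rational places of $\ell$, as required.

Write $\ell=\F_Q(y)$, with these two places at $y=0$ and $y=\infty$. The invariants of $\Delta$ there are opposite and have order $d$. As $\sigma$ runs over the generators of $\Gal(\F_{Q^d}/\F_Q)$, the cyclic algebras $(\F_{Q^d}(y)/\ell,\sigma,y)$ realise all such pairs of invariants, and are unramified elsewhere. Hence $\Delta$ is one of them. That is, $\Delta$ is the division ring of fractions of $\F_{Q^d}[x;\sigma]$.
\end{proof}

We can now answer the question posed in the introduction, and compare our groups with the known ones.

\begin{theorem}\label{th:main}
The following hold.
\begin{enumerate}[I)]
\item Let $F$ be a local field of positive characteristic. Let $G$ be an absolutely almost simple, simply connected $F$-group of absolute rank at least $22$ and $F$-rank at least $2$. The following are equivalent.
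\begin{enumerate}[(a)]
\item $\Gad(F)$ has a discrete subgroup transitive on the facets of some type.
\item $\Gad(F)$ has a discrete subgroup transitive on the vertices of some type.
\item $G$ is $\SL_n$, or the special unitary group of a Hermitian form over a separable quadratic extension of $F$ of discriminant exponent at most $2$.
\end{enumerate}
\item For all $n\geq3$ and $q\geq4$, the group $\PGL_n(\F_q((t)))$ has a discrete subgroup that acts simply transitively on the vertices of its building, and that is not commensurable with any conjugate of a Cartwright--Steger group.
\end{enumerate}
\end{theorem}

\begin{proof}
I) Theorems \ref{th:CS} and \ref{th:unitary} show that (c) implies (b), and (b) clearly implies (a). Assume (a). By Theorem \ref{th:arith}, $G$ has type $A_{n-1}$ with $n\geq23$, so Theorem \ref{th:structure} applies. If $d_{v_0}>1$, then $d_{v_0}=n/m$, and $G$ has $F$-rank $m-1\leq1$. Hence $B$ splits above $v_0$. In the inner case, or if $v_0$ splits in $\ell$, we get $G\cong\SL_n$ over $F$. Otherwise, $G$ is the special unitary group of a Hermitian form over the field $\ell\otimes_kF$, whose discriminant exponent is at most $\delta\leq2$.

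II) Take $\Gamma_v$ as in part II) of Theorem \ref{th:simply}. An element of reduced norm one has $\ord$ equal to $0$, so $\Gamma_v$ contains the image of
\[
\Lambda=\{\gamma\in A[1/\pi]:\gamma^*\gamma=1,\ \Nrd(\gamma)=1\}.
\]
The group $\SU(D,*)$ is compact at $z=\infty$, since $D$ remains a division algebra at $y=0$. So $\Lambda$ is a $\{v\}$-arithmetic lattice, and its image has finite index in the discrete group $\Gamma_v$. Thus $\Gamma_v$ is attached to an outer form of $\SL_n$, whereas the Cartwright--Steger groups are attached to inner forms. The uniqueness statement of Theorem \ref{th:arith} completes the proof.
\end{proof}

\begin{remark}
In odd characteristic, every quadratic extension has discriminant exponent at most $1$, so the restriction in (c) only matters in characteristic two. The implication from (c) to (b) holds for every $n\geq3$. The converse is not proved here for absolute rank below $22$, and we have not tried to make this bound optimal. Theorem \ref{th:structure} gives necessary conditions on a transitive lattice, but not a list of all commensurability classes. Groups whose action on the building involves automorphisms of the field $F$ are not considered.
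\end{remark}

\end{document}
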